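# Symmetry and closed Reeb orbits on links of quotient singularities

Claude

*Autonomous unpublished manuscript*

## Abstract

The contact homology of the link of $\mathbb C^n/G$ counts the conjugacy classes of $G$. We show that closed Reeb orbits also detect whether $G$ is abelian. A dynamically convex hypersurface in $\mathbb C^n$ with finitely many closed characteristics has no more symmetry than an irrational ellipsoid: every finite group of linear symplectic or antisymplectic symmetries preserves such an ellipsoid. In particular, a periodic Fermi–Pasta–Ulam chain with convex potential has infinitely many periodic orbits on every energy level. When the group has a central element of prime order without fixed vectors, we remove convexity and obtain a growth estimate. For every contact form on the link of a non-cyclic isolated quotient singularity, the reciprocals of the periods of the simple Reeb orbits have divergent sum. The results hold in all dimensions and need no nondegeneracy.

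## 1 Introduction

This paper combines variational methods for periodic orbits, Conley–Zehnder index theory, Smith theory and the structure of finite groups. Its aim is to decide when symmetry forces a Reeb flow to have infinitely many closed orbits.

Section 1 states the results and outlines the proofs, and Section 2 collects background. Section 3 constructs a finite dimensional model for the action filtration, and Section 4 proves two uniform bounds for it. The two main theorems are proved in Sections 5 and 6.

### 1.1 McKay correspondence and links of quotient singularities

Let $G\subset U(n)$ be a finite group acting freely on $S^{2n-1}$. The link of the singularity $\mathbb C^n/G$ is the contact manifold $(S^{2n-1}/G,\xi_G)$. For $G\subset SU(2)$, Digiosia [D] and Digiosia–Nelson [DN] express its cylindrical contact homology in terms of the number of conjugacy classes of $G$. McLean–Ritter [MR] obtain a parallel result for crepant resolutions.

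The contact forms in [D] have two embedded orbits below a given action when $G$ is cyclic, and three otherwise. In both cases the ranks of the homology are bounded, so the Gromoll–Meyer argument says nothing about orbits of larger action. We show that the cyclic and non-cyclic cases nevertheless have very different dynamics, and we treat non-free actions as well.

### 1.2 Definitions

Let $V=\mathbb C^n$, with its real inner product and the form $\lambda=\frac12\langle iz,dz\rangle$. A smooth compact hypersurface $\Sigma\subset V$ is *star-shaped* if each ray from the origin meets it once, transversally. Let $H$ be the function that is homogeneous of degree 2 and equals 1 on $\Sigma$. The flow $\phi^s$ of $\dot z=i\nabla H(z)$ restricts to the Reeb flow of $\lambda|_\Sigma$.

A *closed characteristic* $\gamma$ is the image of a closed Reeb orbit, and $T(\gamma)$ is its minimal period. We call $\Sigma$ *dynamically convex* if every closed orbit satisfies $\mu_-\ge n+1$ (see Section 2.1). Hypersurfaces with positive definite second fundamental form have this property [HWZ].

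A *symmetry* of $\Sigma$ is a unitary or antiunitary map $a$ with $a\Sigma=\Sigma$. We set $\epsilon(a)=1$ in the first case and $\epsilon(a)=-1$ in the second, so that $a\phi^s=\phi^{\epsilon(a)s}a$. For a group $G$ of symmetries, put $G_0=\ker\epsilon$. Any finite group of linear symplectic and antisymplectic maps takes this form after a linear symplectic change of coordinates.

An *irrational ellipsoid* is a hypersurface $\sum|z_j|^2/r_j=1$, in unitary coordinates, with $r_j/r_k\notin\mathbb Q$ for $j\neq k$. It has exactly $n$ closed characteristics.

### 1.3 Main results and connections to other work

**Theorem 1.1.** *Let $G$ be a finite group of unitary and antiunitary maps of $\mathbb C^n$. The following are equivalent.*

1. *Some $G$-invariant dynamically convex hypersurface has finitely many closed characteristics.*
2. *$G_0$ is abelian, and every element of $G\setminus G_0$ is an involution.*
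3. *$G$ preserves an irrational ellipsoid.*

Thus every dynamically convex hypersurface with a nonabelian finite group of unitary symmetries has infinitely many closed characteristics. The theorem also applies to classical systems.

**Corollary 1.2.** *Let $W:\mathbb R^n\to\mathbb R$ be smooth, with positive definite Hessian and a minimum at $0$. Suppose that $W$ is invariant under an orthogonal map of finite order at least 3. Then $\frac12|p|^2+W(q)$ has infinitely many periodic orbits on every energy level above the minimum.*

*This applies to the periodic Fermi–Pasta–Ulam chain $W=\sum_{j\in\mathbb Z/N}U(q_{j+1}-q_j)$ on $\{\sum q_j=0\}$, for every $N\ge3$ and every smooth $U$ with $U''>0$.*

The second theorem places no condition at all on the indices.

**Theorem 1.3.** *Let $\Sigma$ be star-shaped, and let $g$ be a unitary symmetry of prime order without the eigenvalue 1. If*
$$\sum_\gamma \frac1{T(\gamma)}<\infty,$$
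*where $\gamma$ runs over the closed characteristics, then one closed characteristic is preserved by all symmetries $a$ satisfying $aga^{-1}=g^{\epsilon(a)}$.*

**Corollary 1.4.** *The sum of the reciprocal periods of the simple closed Reeb orbits diverges in each of the following cases.*

1. *Every contact form on $(S^{2n-1}/G,\xi_G)$, where $G\subset U(n)$ acts freely and is not cyclic.*
2. *Every star-shaped hypersurface invariant under a finite $G\subset U(n)$ that contains a scalar other than 1 and has no invariant complex line.*
3. *Every star-shaped hypersurface with an antiunitary symmetry $j$ satisfying $j^2=-1$.*

Divergence implies that, for every $\delta>0$, there are arbitrarily large $T$ with more than $T/(\log T)^{1+\delta}$ simple orbits of period at most $T$. Case 1 is false for every cyclic group, since cyclic groups preserve irrational ellipsoids.

**Remark 1.5.** (Earlier results) In dimension three, a Reeb flow on $S^3/G$ with $G$ non-cyclic has infinitely many simple orbits by work of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CHHL1, CHHL2]. Their methods are special to that dimension.

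In higher dimensions, the published bounds under symmetry assumptions that we know of are finite. Liu–Long–Zhu [LLZ] and Liu [Li] find $n$ orbits on convex hypersurfaces with certain cyclic symmetries. Abreu–Liu–Macarini [ALM] find one symmetric orbit on every lens space, and two under dynamical convexity.

The closest work is that of Çineli, Ginzburg and Gürel [CGG1, CGG2]. They prove that a dynamically convex hypersurface has at least $n$ closed characteristics. They also prove that its filtered symplectic homology has rank one if there are only finitely many. Lemma 6.1 is this last theorem in our model, proved by their method. It implies that the homologically visible orbits are invariant under all symmetries. The new task is to show that these orbits, which may be degenerate, cannot all lie in a proper fixed subspace.

**Remark 1.6.** (Sources of the method) Playing a Smith inequality against a bound on bar lengths is due to Shelukhin [Sh], and Allais [Al] gave a finite dimensional version. The passage to long action intervals comes from [CGG1]. Related arguments for closed geodesics, including the use of two commuting involutions, appear in [OA, CDZ]. Section 4 is modeled on the join arguments of Givental [Gi] and Granja–Karshon–Pabiniak–Sandon [GKPS], and on the boundary depth bound of Kislev–Shelukhin [KS].

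**Remark 1.7.** (What remains open) We do not know whether Theorem 1.1 holds for all star-shaped hypersurfaces. We also do not address the conjecture that every star-shaped hypersurface has at least $n$ closed characteristics.

### 1.4 Structure of the proofs

We replace filtered symplectic homology by the homology of compact manifolds $Y^h_{t,\ell}$. Their topology changes only when $t\ell$ is the length of an orbit that closes up to $h$. The twist $h$ plays the role of the conjugacy class in the McKay correspondence.

For Theorem 1.3, let $p$ be the order of $g$. We measure by an integer $e$ how far the cohomology of $Y/\langle g\rangle$ is from that of a lens space. Smith theory shows that the value of $e$ for contractible loops of length $p\ell$ is at least the sum of its values over all twists at length $\ell$. A convergent sum of reciprocal periods forces $e$ to be bounded. Hence $e$ vanishes for the twist $g$ on long intervals. On these intervals a critical level can carry only one visible orbit, which is then invariant.

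For Theorem 1.1, the spaces $Y$ are homology spheres. If condition 2 fails, we find a subgroup $A\ne1$ for which the codimension of $Y^A$ in $Y$ is constant modulo some integer at least 4. The codimension changes by at most 2 at a time, so it is constant. Dynamical convexity, however, forces it to grow linearly.

## 2 Background: Conley–Zehnder indices and Smith theory

### 2.1 The Conley–Zehnder index

Let $\Psi$ be a path in $Sp(2r)$ starting at the identity. We write $\mu_-(\Psi)$ for the lower semicontinuous extension of the Conley–Zehnder index, $\Delta(\Psi)$ for the mean index, and $\nu(\Psi)$ for the dimension of the fixed space of the endpoint. All three are additive under direct sums. By [Lo, Ch. 10] and [SZ, Lemma 3.4],
$$\Delta-r\le\mu_-\le\mu_-+\nu\le\Delta+r,\qquad \mu_-<\Delta+r.\tag{2.1}$$
By Long's iteration formula [Lo, Theorem 9.3.1], there are integers $\alpha,\beta$ and finitely many $\theta_j\in(0,1)$ with
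$$\mu_-(\Psi^k)=\alpha k+\beta+2\sum_j\lceil k\theta_j\rceil,\qquad \Delta(\Psi)=\alpha+2\sum_j\theta_j.\tag{2.2}$$

For a closed orbit $\gamma$, possibly iterated, let $\Psi_\gamma$ be the linearized flow of $H$ on $V$. Its endpoint fixes the radial vector and the Reeb vector. The usual indices of $\gamma$ are
$$\mu_-(\gamma)=\mu_-(\Psi_\gamma)+1,\qquad\nu(\gamma)=\nu(\Psi_\gamma)-2,\qquad\Delta(\gamma)=\Delta(\Psi_\gamma).$$

### 2.2 Smith theory

We use three classical facts [Br, Chs. III and VII], [Bo, Ch. XIII]. The spaces are compact subsets of manifolds with finite dimensional Čech cohomology. The empty set counts as a sphere of dimension $-1$.

**(S1)** If a finite $q$-group $P$ acts on a pair $(X,X')$, then
$$\dim H^*(X^P,X'^P;\mathbb F_q)\le\dim H^*(X,X';\mathbb F_q).$$
The fixed set of a mod $q$ homology sphere is a mod $q$ homology sphere.

**(S2)** (Borel's formula) Let an elementary abelian $q$-group $A$ act on a mod $q$ homology $D$-sphere, and let $D^B$ be the dimension of the sphere fixed by $B\subset A$. Then
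$$D-D^A=\sum_{[A:B]=q}(D^B-D^A).$$

**(S3)** Let $\Pi$ be $\mathbb Z/q$ with $q$ odd and coefficients $\mathbb F_q$, or the circle with coefficients $\mathbb Q$. Let $\Pi$ act on a homology $D$-sphere $Y$, with fixed set a homology $D'$-sphere. The equivariant Thom class of the cone on $Y$ restricts to a nonzero multiple of $y^{(D-D')/2}$ times that of $Y^\Pi$, where $y$ generates $H^2(B\Pi)$. This has two consequences.

- If a homeomorphism $c$ normalizes $\Pi$ and multiplies $y$ by $r$, then $\deg(c|Y)=r^{(D-D')/2}\deg(c|Y^\Pi)$ in the coefficient field.
- If $\Pi$ is the circle and $D'$ is odd, then $\chi(Y/\Pi)=(D-D')/2$.

## 3 Geometric setup and dynamics

### 3.1 The dual action and its reduction

We use the dual action principle of Clarke and Ekeland, in the form adapted to star-shaped hypersurfaces [Ek, Vi].

**Notation 3.1.** Let $\Lambda$ be a Lipschitz constant for $\nabla H$, and choose $\mu>0$ with $\mu|z|^2\le2H(z)\le\Lambda|z|^2$. Fix $K>3\Lambda$ with $K/\pi$ irrational. For a positive integer $\ell$ and a unitary map $h$ of finite order:

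- $\mathcal H=L^2([0,\ell];V)$;
- $L=-i\,d/ds$, with boundary condition $z(\ell)=hz(0)$;
- $R=(L+K)^{-1}$, which exists because the eigenvalues of $L$ lie in $\pi\mathbb Q$;
- $E$ is the span of the eigenvectors of $L$ with eigenvalues in $[-5K,5K]$, and $S(E)$ is its unit sphere.

Let $\tau:[0,\ell]\to[-3,3]$ be measurable. The function $F_\tau=\tau(s)H(z)+\frac K2|z|^2$ is strongly convex in $z$. With $F_\tau^*$ its Legendre transform, set
$$\Phi_\tau(u)=\int_0^\ell F_\tau^*(s,u(s))\,ds-\tfrac12\langle Ru,u\rangle,\qquad O_\tau=\{\Phi_\tau<0\}.$$
The functional $\Phi_\tau$ is homogeneous of degree 2, has Lipschitz gradient, and decreases as $\tau$ increases.

A point $u$ is critical exactly when $z=Ru$ solves $\dot z=i\tau\nabla H(z)$ with $z(\ell)=hz(0)$. Nonzero critical points therefore correspond to nonzero solutions of $\phi^T(z)=hz$, where $T=\int\tau$. We call $\tau$ *regular* if there are none. This is an open condition on $T$.

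The integrand $F_\tau^*$ is strongly convex with constant $1/(2K)$, while $\|R\|\le1/(4K)$ on $E^\perp$. So $\Phi_\tau$ is strongly convex along $E^\perp$. Define
$$\varphi_\tau(v)=\min_{w\in E^\perp}\Phi_\tau(v+w),\qquad Y_\tau=\{v\in S(E):\varphi_\tau(v)\le0\}.$$
The minimizer is unique and Lipschitz in $v$. The function $\varphi_\tau$ is homogeneous of degree 2 with Lipschitz gradient, and its critical points correspond to those of $\Phi_\tau$.

The projection $O_\tau\to\{\varphi_\tau<0\}$ is a homotopy equivalence, by moving linearly to the minimizer in each fiber. If $\tau$ is regular, Euler's identity shows that $0$ is a regular value of $\varphi_\tau|_{S(E)}$. Then $Y_\tau$ is a compact $C^1$ manifold with boundary, and $Y_\tau\simeq O_\tau$ compatibly with inclusions.

**Lemma 3.2.** *If $(1-\sigma)\tau_0+\sigma\tau_1$ is regular for all $\sigma\in[0,1]$, then $Y_{\tau_0}$ and $Y_{\tau_1}$ are isotopic. If also $\tau_0\le\tau_1$, the inclusion is a homotopy equivalence. Both statements hold equivariantly for any group of isometries preserving the family.*

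*Proof.* Near its zero level in $S(E)$, the family $\varphi_\sigma$ defines a Lipschitz vector field $-\partial_\sigma\varphi\cdot\nabla\varphi/|\nabla\varphi|^2$. After cutting off, its flow carries $Y_{\tau_0}$ to each member of the family. In the monotone case this isotopy stays inside $Y_{\tau_1}$. ∎

Now let $h$ be a symmetry and let $\tau$ be a constant $t\in(0,3)$. We write $Y^h_{t,\ell}$, omitting indices that are understood, and extend functions by $u(s+\ell)=hu(s)$. Time translation gives an action of a circle $\mathbb T$. A symmetry $a$ with $aha^{-1}=h^{\epsilon(a)}$ acts by
$$(a\cdot u)(s)=a\,u(\epsilon(a)s).$$
These actions commute with $L$ and preserve $\Phi_t$.

**Remark 3.3.** (Fixed sets are models of the same kind) Since the minimizer is unique, reduction commutes with restriction to a fixed subspace. Hence, when the twist is 1:

- the elements of $Y^1_{t,k\ell}$ satisfying $u(s+\ell)=hu(s)$ form $Y^h_{t,\ell}$, for a unitary symmetry $h$ with $h^k=1$;
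- for a group $A$ of unitary symmetries, $Y^A$ is the model of $\Sigma\cap V^A$;
- the $\mathbb T$-fixed set of $Y$ is the sphere $S(V)$ of constant loops.

If $h$ does not have the eigenvalue 1, then $\mathbb T$ has no fixed points. In either case $\chi(Y)=0$ at regular $t$.

For $h=1$, put $k_\ell=\lceil K\ell/2\pi\rceil$ and $\kappa=2k_\ell-1$. We call $j$ the *normalized degree* of $H_{j+n\kappa-1}$.

**Lemma 3.4.** *For $h=1$ and small $t>0$, the space $Y_t$ is a homotopy sphere of normalized degree $n$.*

*Proof.* Let $Y[c]$ be the model for the Hamiltonian $c|z|^2/2$. For small $c>0$, its quadratic form is nondegenerate, and is negative exactly on the eigenvalues of $L$ in $(-K,0]$. So $Y[c]\simeq S^{2nk_\ell-1}$. We have
$$Y[t\mu]\subset Y_t\subset Y[t\Lambda]\subset Y_{t\Lambda/\mu}.$$
For small $t$, both composites of two consecutive inclusions are homotopy equivalences by Lemma 3.2. Hence all three inclusions are. ∎

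### 3.2 Critical circles

Assume from now on that only finitely many closed characteristics have period below any given bound. This holds under the hypotheses of both theorems.

For $v\neq 0$ with minimizer $u$, we have $\partial_t\varphi_t(v)=-\int H(\nabla F_t^*(u))<0$. The equation $\varphi_{\vartheta(v)}(v)=0$ therefore defines a function $\vartheta$, with locally Lipschitz gradient, on an open subset of $S(E)$. The spaces $Y_t$ grow by the sublevel sets of $\vartheta$.

The critical set of $\vartheta$ at level $t$ has one circle $\mathcal C$ for each closed characteristic on which $\phi^{t\ell}=h$. The function $\vartheta$ is smooth near these circles (Lemma A.1). Write $C_*(\mathcal C)$ for the *local homology*, that is, the homology of the Conley index of $\mathcal C$ for the gradient flow. Call $\mathcal C$ *visible* if $C_*(\mathcal C)\ne0$.

**Lemma 3.5.** *Use coefficients in a field.*

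1. *If $t_-<t_+$ are regular and enclose one critical value, then $H_*(Y_{t_+},Y_{t_-})=\bigoplus C_*(\mathcal C)$.*
2. *The Poincaré polynomial of $C_*(\mathcal C)$ is $1+z$ times a polynomial with nonnegative coefficients.*
3. *If $h=1$ and $\mathcal C$ corresponds to $\gamma$, the normalized degrees of $C_*(\mathcal C)$ lie in $[\mu_-(\gamma),\Delta(\gamma)+n]$, and hence within $n$ of $\Delta(\gamma)$.*
4. *Let a finite $q$-group of symmetries of the model fix $\mathcal C$ pointwise. If $\mathcal C$ is visible over $\mathbb F_q$ in the fixed subspace, then it is visible over $\mathbb F_q$.*

*Statements 1 and 2 also hold in the quotient by a finite group of unitary symmetries that commutes with $h$ and acts freely.*

*Proof.* Statement 1 is standard Morse theory [Ch, Ch. I].

An invariant index pair of $\mathcal C$ fibers over a circle, with fiber an index pair for $\vartheta$ on a normal slice. In the Wang sequence, the kernel and cokernel of one minus the monodromy have equal dimension in each degree. This gives 2.

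The nullity of $\varphi_t$ at a critical point is $\nu(\Psi_\gamma)$, and its Morse index is $\mu_-(\Psi_\gamma)+n\kappa$. This is the index theorem for the dual action [Vi], [Lo, Ch. 15], with the constant read off from $H=|z|^2/2$. On the slice the index is the same and the nullity is $\nu(\gamma)$. By the shifting theorem [GM, Ch], the normalized degrees lie in $[\mu_-(\gamma),\mu_-(\gamma)+\nu(\gamma)+1]$. Now (2.1) gives 3.

For 4, the fixed set of an invariant index pair is an index pair in the fixed subspace, so (S1) applies. ∎

## 4 Bounds on filtered homology

Except in Proposition 4.3(a), this section assumes that $g$ is as in Theorem 1.3, of order $p$. Put $\Gamma=\langle g\rangle$, take coefficients in $\mathbb F_p$, and let $h\in\Gamma$. The group $\Gamma$ acts pointwise on $\mathcal H$, freely away from $0$.

The ring $H^*(B\Gamma)$ has dimension one in each degree. It is generated by a class $\theta$ of degree 1 and its Bockstein $y$, and multiplication by $y$ is injective. If $\Gamma$ acts freely on the sphere of a representation of complex dimension $w$, the Euler class is a nonzero multiple of $y^w$.

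For an invariant open cone $O$ not containing $0$ in a representation $X$, define
$$M(O)=H^*_\Gamma(X,O),\qquad N(O)=\ker\big(M(O)\to H^*(B\Gamma)\big),\qquad e(O)=\dim N(O).$$
Up to a shift, $N(O)$ is the cokernel of $H^*(B\Gamma)\to H^*(O/\Gamma)$. It contains all the $y$-torsion of $M(O)$. At regular parameters we write $e(Y)$ for $e(O)$.

**Remark 4.1.** (Sums of functions) Let $f$ and $f'$ be invariant, continuous and homogeneous of degree 2 on $X$ and $X'$. Then
$$M(\{f+f'<0\})\cong H^*_\Gamma\big((X,\{f<0\})\times(X',\{f'<0\})\big).$$
Indeed, $\{f+f'<0\}$ is covered by its intersections with $\{f<0\}$ and $\{f'<0\}$, which overlap in $\{f<0,\ f'<0\}$. The first piece retracts onto $\{f<0\}\times0$ by shrinking the second coordinate, and similarly for the second piece. The claim follows from Mayer–Vietoris.

### 4.1 Torsion has bounded order

**Lemma 4.2.** *For all $\ell$ and $\tau$, we have $y^{4n+1}N(O_\tau)=0$.*

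*Proof.* *Step 1: gluing to the inverse flow.* On $[0,2\ell]$, let $\tilde\tau$ be $\tau$ followed by $-\tau$, and use the twist $-1$. Every multiple of $\tilde\tau$ has integral zero and so is regular. By Lemma 3.2, the resulting cone $\tilde O$ is equivalent to the negative cone of a nondegenerate quadratic form. Its quotient is a lens space up to homotopy, so $N(\tilde O)=0$.

*Step 2: cutting.* On the same Hilbert space $\mathcal H\oplus\mathcal H$, consider $\Phi_\tau\oplus\Phi_{-\tau}$, with negative cone $O^\oplus$. The two functionals differ only in the resolvent. The resolvents agree on
$$\mathcal M=\{(L+K)\zeta:\ \zeta\in H^1([0,2\ell];V),\ \zeta(0)=\zeta(\ell)=\zeta(2\ell)=0\}.$$
This subspace is closed. Its orthogonal complement consists of the piecewise solutions of $(L+K)\psi=0$, and is isomorphic to $V^2$. Thus $Z=\tilde O\cap\mathcal M=O^\oplus\cap\mathcal M$ is a transverse zero set of an equivariant map to $V^2$ in both cones.

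For either cone $O$, consider restriction $H^*(O/\Gamma)\to H^*(Z/\Gamma)$ and the Gysin map in the other direction. Both preserve the image of $H^*(B\Gamma)$, and both composites are multiplication by the Euler class of $V^2$. Applying this to $\tilde O$ gives $y^{2n}N(Z)=0$. Applying it to $O^\oplus$ then gives $y^{4n}N(O^\oplus)=0$.

*Step 3: removing the second factor.* Let $O=\{\varphi_\tau<0\}$ and $O'=\{\varphi_{-\tau}<0\}$ in $E$, and put $w=\dim_{\mathbb C}E$. By Remark 4.1,
$$M(O^\oplus)\cong H^*_\Gamma\big((E,O)\times(E,O')\big).$$
Let $j\ge0$ be minimal with $y^j=0$ on $O'/\Gamma$. We claim that there is an invariant open cone $O''$, with $O'\cup O''=E\setminus0$, on whose quotient $y^{w-j+1}$ vanishes.

If $j=0$, take $O''=E\setminus0$. Otherwise, the generator of $H_{2j-2}(S(E)/\Gamma)$ is carried by a compact subset of $(O'\cap S(E))/\Gamma$. Its Poincaré dual, a nonzero multiple of $\theta y^{w-j}$, vanishes off that compact set. So does the Bockstein $y^{w-j+1}$, which proves the claim.

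Lift $y^j$ to $\beta'\in M(O')$ and $y^{w-j+1}$ to $\beta''\in M(O'')$. The product $\beta'\beta''\in M(E\setminus0)$ maps to $y^{w+1}$. It is therefore a nonzero multiple of $y$ times the Thom class of $E$.

If $\alpha\in N(O)$, then $\alpha\times\beta'\in N(O^\oplus)$, so $y^{4n}\alpha\times\beta'=0$. Multiplying by $\beta''$ and using the Thom isomorphism gives $y^{4n+1}\alpha=0$. ∎

### 4.2 Continuation maps

**Proposition 4.3.** *There is a constant $C$, depending only on $K$ and $\mu$, with the following property. Let $\ell\ge6C$, and let $t<t'$ be regular, with $0<t\le2$ and $C\le(t'-t)\ell\le2C$.*

(a) *For $h=1$ and any star-shaped $\Sigma$, the inclusion $Y_t\subset Y_{t'}$ is zero on reduced homology with any coefficients.*

(b) *For $h\in\Gamma$, the group $H^*(Y_{t'}/\Gamma,Y_t/\Gamma)$ is nonzero, and its dimension is at least $e(Y_{t'})$.*

*Proof.* *Step 1: reparametrization.* Let $J=[0,(t'-t)\ell]$. Let $\tau_0$ vanish on $J$ and be constant elsewhere, with integral $t\ell$. Put $\tau_1=\tau_0+1_J$. Both take values in $[0,3]$.

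Interpolate linearly from the pair $(\tau_1,\tau_0)$ to the constant pair $(t',t)$. The integrals do not change. For two nearby members of this family, the pointwise maxima give a third pair, into which both include by equivariant homotopy equivalences (Lemma 3.2). It therefore suffices to study the inclusion $O_{\tau_0}\subset O_{\tau_1}$.

*Step 2: two quadratic comparisons.* For $m\in\{0,\mu\}$, let $\Phi^{(m)}$ be $\Phi_{\tau_0}$ with the integrand on $J$ replaced by $|u|^2/(2(K+m))$. Then
$$\Phi_{\tau_1}\le\Phi^{(\mu)}\le\Phi^{(0)}=\Phi_{\tau_0}.$$
If $\zeta$ is smooth and supported in the interior of $J$, and $w=(L+K)\zeta$, then $Rw=\zeta$. Expanding gives
$$\Phi^{(m)}(u+w)=\Phi^{(m)}(u)+\frac{\langle u,(L-m)\zeta\rangle}{K+m}+\frac{\langle(L+K)\zeta,(L-m)\zeta\rangle}{2(K+m)}.\tag{4.1}$$

Let $b$ be a bump function on $(0,1)$, and set $\eta_0(s)=b(s/c)e^{i\mu s/2}$. For a real polynomial $P$, the ratio $\langle P(L)\eta_0,\eta_0\rangle/\|\eta_0\|^2$ tends to $P(\mu/2)$ as $c\to\infty$. Fix $c$ so large that this ratio is

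- positive for $P_+(x)=(x+K)x(x-\mu)^2$, and
- negative for $P_-(x)=(x+K)(x-\mu)x^2$.

Put $C=5c$. Let $\mathcal N\cong V^5$ be spanned by five translates of $\eta_0$ with disjoint supports in $J$, multiplied by vectors of $V$. Define
$$U=\big(L(L-\mu)\mathcal N\big)^\perp,\qquad W_+=(L+K)(L-\mu)\mathcal N,\qquad W_-=(L+K)L\,\mathcal N.$$

The positivity of $P_+$ gives $\mathcal H=U\oplus W_+$. By (4.1), on this sum $\Phi_{\tau_0}$ is its restriction to $U$ plus a positive definite form. Hence $O_{\tau_0}$ retracts equivariantly onto $O_{\tau_0}\cap U$. Also by (4.1),
$$\Phi_{\tau_1}(u+w)\le\Phi_{\tau_0}(u)+Q(w)\qquad(u\in U,\ w\in W_-),\tag{4.2}$$
where $Q$ is a negative definite form on $W_-\cong V^5$.

*Step 3: conclusions.* Fix a nonzero $w\in W_-$. By (4.2), the homotopy $(1-\sigma)u+\sigma w$ contracts $O_{\tau_0}\cap U$ inside $O_{\tau_1}$. This proves (a).

By (4.2) and Remark 4.1, the restriction $M(O_{\tau_1})\to M(O_{\tau_0})$ factors through
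$$H^*_\Gamma\big((U,O_{\tau_0}\cap U)\times(W_-,W_-\setminus0)\big)\cong M(O_{\tau_0}).$$
The second map in this factorization is multiplication by a nonzero multiple of $y^{5n}$.

The first map sends torsion to torsion. Since $5n\ge4n+1$, Lemma 4.2 shows that the restriction kills $N(O_{\tau_1})$. The restriction is not onto, because $M(O_{\tau_0})$ is nonzero and bounded below in degree, while the image is divisible by $y$. The exact sequence of the triple now gives (b). ∎

## 5 Star-shaped hypersurfaces

We prove Theorem 1.3, keeping the notation of Section 4. Let $x_1,x_2,\dots$ be the simple closed orbits, with periods $a_i$, and assume $\sum1/a_i<\infty$.

Call $t\in(1,2)$ *generic* if no $tp^j$ is the period of a closed orbit. All but countably many $t$ are generic, and a generic $t$ is regular for every $\ell=p^j$ and every $h\in\Gamma$. Put
$$e_j^h(t)=e(Y^h_{t,p^j}).$$

### 5.1 Comparing the conjugacy classes

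**Lemma 5.1.** *For generic $t$, we have $e^1_{j+1}(t)\ge\sum_{h\in\Gamma}e_j^h(t)$.*

*Proof.* For any of our models, write $\bar S=S(E)/\Gamma$ and $\bar Y=Y/\Gamma$. The map $H^*(B\Gamma)\to H^*(\bar S)$ is onto, so the exact sequence of the pair gives
$$2e(Y)=\dim H^*(\bar Y)+\dim H^*(\bar S,\bar Y)-\dim H^*(\bar S).\tag{5.1}$$

Take the model with twist 1 and length $p^{j+1}$. Translation by $p^j$ is an action of $\mathbb Z/p$ on $\bar S$. A point is fixed exactly when $u(s+p^j)=hu(s)$ for some $h\in\Gamma$. By Remark 3.3, the fixed set of $(\bar S,\bar Y)$ is the disjoint union over $h\in\Gamma$ of the corresponding pairs with twist $h$ and length $p^j$.

The eigenvalues of $g$ are primitive $p$th roots of unity. Therefore, on each joint eigenspace of $g$ and the translation, the translation agrees with exactly one $h\in\Gamma$. So $E$ is the direct sum of the $p$ twisted spaces. Since $\dim H^*(\bar S)=\dim_{\mathbb R}E$, the last term of (5.1) is additive over $h$. Applying (S1) to the other two terms proves the lemma. ∎

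### 5.2 Boundedness

**Lemma 5.2.** *The integers $e^1_j(t)$, for $j\ge0$ and generic $t$, are bounded.*

*Proof.* By Lemma A.2, the local homology in $\bar S$ of any iterate of $x_i$ at a level in $[\frac12,2]$ has dimension at most some $B_i$. Choose $r$ with $2C\sum_{i>r}1/a_i<\frac14$, and put
$$B=\sum_{i\le r}B_i\,(2C/a_i+1).$$
Call $T$ *clear* if $[T-2C,T]$ contains no positive multiple of any $a_i$ with $i>r$. If $j$ is large, $t$ is generic and $tp^j$ is clear, then Proposition 4.3(b) and Lemma 3.5 give $e^1_j(t)\le B$.

Now fix $j_0$ and a generic $t_0$. Let $I\subset(1,2)$ be an interval around $t_0$ of regular values for $\ell=p^{j_0}$. Choose $r'\ge r$ with $4C\sum_{i>r'}1/a_i<|I|/4$. We estimate the measure of the points of $p^jI$ that are not clear.

- The orbits with $r<i\le r'$ account for at most $\frac14|I|p^j+O(1)$.
- An orbit with $i>r'$ has at most $2p^j/a_i$ multiples below $2p^j$. Together these orbits account for at most $\frac14|I|p^j$.

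So for large $j$ there is a generic $t\in I$ with $tp^j$ clear. By Lemma 5.1,
$$e^1_{j_0}(t_0)=e^1_{j_0}(t)\le e^1_j(t)\le B.\qquad∎$$

### 5.3 Proof of Theorem 1.3

Choose $j_0$ and a generic $t_0$ at which $e^1_j(t)$ is maximal, and let $I$ be as above. By Lemma 5.1, $e^1_j(t)$ equals this maximum for all $j\ge j_0$ and all generic $t\in I$. The same lemma then forces $e^g_j(t)=0$. By local constancy, this holds for every $t\in I$ that is regular for the twist $g$.

Take $j$ large, and work with twist $g$ and length $p^j$. By Proposition 4.3(b), some critical value in $I$ has nonzero relative cohomology. Let $\bar Y_-\subset\bar Y_+$ be the quotients just below and just above it.

Since $e=0$, each $H^*(\bar Y_\pm)$ is a quotient of $H^*(B\Gamma)$ by a graded ideal closed under the Bockstein. Such an ideal consists of all classes of degree at least some $d_\pm$. These integers are even, because $\chi(\bar Y_\pm)=0$.

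The space $\bar Y_+$ is covered by an open set that deforms into $\bar Y_-$ and a tubular neighborhood of the critical circles. The class $y$ vanishes on the latter. Hence $y^{d_-/2+1}=0$ on $\bar Y_+$, and
$$0<\dim H^*(\bar Y_+,\bar Y_-)=d_+-d_-\le2.$$
By Lemma 3.5, each visible circle contributes at least 2. So exactly one circle at this level is visible.

On the characteristics at this level, $g$ acts as a time translation. They therefore correspond bijectively to the critical circles in $\bar S$. Every symmetry $a$ with $aga^{-1}=g^{\epsilon(a)}$ acts on $\bar S$ and preserves $\vartheta$. It must preserve the unique visible circle, and hence the corresponding characteristic. ∎

*Proof of Corollary 1.4.* Suppose that the sum converges. A group of symmetries preserving a closed characteristic acts on it by isometries, with orientation character $\epsilon$.

In case 1, the contact form lifts, up to sign, to a $G$-invariant star-shaped hypersurface. The sum upstairs is at most $|G|$ times the sum downstairs. A nontrivial finite linear group acting freely on a sphere has nontrivial center [Hu, V.8.18], so $G$ has a central element $g$ of prime order. By Theorem 1.3, $G$ acts freely by rotations on a circle. So $G$ is cyclic, a contradiction.

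In case 2, take for $g$ a scalar of prime order in $G$. Let $G_1$ be the kernel of the action on the invariant characteristic. Then $V^{G_1}$ is a nonzero representation of the cyclic group $G/G_1$. It contains an invariant line, a contradiction.

In case 3, take $g=-1$. Then $j$ acts on a characteristic by a reflection, so $j^2=-1$ fixes it pointwise. This is impossible. ∎

## 6 Dynamically convex hypersurfaces

We prove Theorem 1.1. Clearly 3 implies 1.

Assume 2. If $\rho\in G\setminus G_0$ and $a\in G_0$, then $(\rho a)^2=1$, so $\rho$ inverts $G_0$. Being antilinear, $\rho$ then preserves each isotypic subspace of $G_0$ and is a real structure on it. A real orthonormal basis of each subspace gives coordinates in which $G$ preserves every diagonal ellipsoid. If $G=G_0$, any unitary eigenbasis does. So 2 implies 3.

It remains to show that 1 implies 2. Let $\Sigma$ be $G$-invariant and dynamically convex, with simple orbits $x_1,\dots,x_r$ of periods $a_i$. Their mean indices satisfy $\Delta_i\ge2$ by (2.1). The twist is $h=1$ throughout.

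### 6.1 The sublevel sets are homology spheres

**Lemma 6.1.** *For every prime $q$, every $\ell$ and every regular $t\in(0,2)$, the space $Y_{t,\ell}$ is a mod $q$ homology sphere of odd dimension.*

*Proof.* Choose $m_0$ with $m_0a_i>2C+1$ for all $i$, and let $\eta>0$ be small. Let $\theta_{ij}$ be the numbers in (2.2) for $x_i$. The times $T$ at which all $T/(2a_i)$ and $T\theta_{ij}/a_i$ are very close to integers form a set with bounded gaps.

For each large such $T$, formula (2.2) gives even integers $k_i$ and $I_i$ with
$$|T-k_ia_i|<\eta,\qquad|k_i\Delta_i-I_i|<\tfrac14,\qquad\mu_-(x_i^{k_i+m})=I_i+\mu_-(x_i^m)\quad(1\le m\le m_0).$$
For small $\eta$, we also have $|I_i-T\Delta_i/a_i|<\frac12$.

Let $I$ be a small interval of regular values around $t$. For $\ell'=q^j\ell$ with $j$ large, we can choose $T$ as above with $t'=(T+2\eta)/\ell'\in I$. This $t'$ is regular for $\ell'$. Suppose that $Y_{t',\ell'}$ has reduced mod $q$ homology in normalized degree $d$.

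By Proposition 4.3(a), this homology injects into the relative homology of a preceding window. It is also a quotient of the relative homology, one degree higher, of a following window. By Lemma 3.5, $d$ is a degree of the local homology of some $x_i^{k_i-m}$ with $0\le m\le m_0$. Likewise $d+1$ is a degree for some $x_{i'}^{k_{i'}+m'}$ with $1\le m'\le m_0$. Dynamical convexity gives
$$I_{i'}+n\le d\le I_i+n.$$

Both $I_i$ and $I_{i'}$ are within a distance of $d$ that is independent of $T$. For large $T$, this forces $\Delta_i/a_i=\Delta_{i'}/a_{i'}$, and then $I_i=I_{i'}$. So $d\equiv n\pmod2$, which means that all the reduced homology lies in odd degrees. Since $\chi=0$, the total homology of $Y_{t',\ell'}$ has dimension 2.

Now apply (S1) to translation by $\ell$. The total homology of $Y_{t',\ell}\simeq Y_{t,\ell}$ has dimension at most 2. This space is nonempty with $\chi=0$, which proves the lemma. ∎

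**Corollary 6.2.** *Let $B\subset G_0$ be a $q$-group with $V^B\neq0$, and use coefficients $\mathbb F_q$. For regular $t\in(0,2)$, the space $Y_t^B$ is a homology sphere of odd dimension. At a critical value this dimension increases by 0 or 2, and at most one circle is visible. If one is, its local homology has rank one in each of the degrees $D_-+1$ and $D_+$, where $D_\pm$ are the dimensions before and after.*

*Proof.* The first claim follows from (S1) and $\chi=0$. If the inclusion of the two spheres is not a homology isomorphism, the relative homology has rank one in degrees $D_-+1$ and $D_+$. By Lemma 3.5(2), these degrees are consecutive and come from a single circle. ∎

### 6.2 Three types of subgroups

**Lemma 6.3.** *If condition 2 fails, then $G$ has a subgroup $P$ containing a nontrivial normal elementary abelian $q$-group $A\subset G_0$, of one of the following types.*

- *Type I: $P$ is a $q$-group and $|A|=q$.*
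- *Type II: $|A|=q$ is odd, and $P=\langle A,c\rangle$, where $cac^{-1}=a^{\rho}$ on $A$ and $\epsilon(c)\rho\not\equiv1\pmod q$.*
- *Type III: $A$ has rank at least 2, and $P=A\rtimes\langle c\rangle\subset G_0$, where $c$ has order a power of a prime $p\neq q$ and acts irreducibly on $A$.*

*Moreover, $A$ acts trivially whenever $P$ acts on a circle by isometries with orientation character $\epsilon$.*

*Proof.* Suppose first that $G_0$ is nonabelian, and let $P\subset G_0$ be a minimal nonabelian subgroup. By Miller–Moreno [MM], either $P$ is a $q$-group, or $P=A\rtimes\langle c\rangle$ with $A$ an elementary abelian $q$-group on which $c$, of order a power of another prime, acts irreducibly and nontrivially.

In the first case, take $A$ of order $q$ in $[P,P]\cap Z(P)$. In the second we have type II or III, according to the rank of $A$. In both cases $A\subset[P,P]$, so $A$ acts trivially on a circle on which $P$ acts by rotations.

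Suppose instead that some $b\in G\setminus G_0$ has $b^2\ne1$. If 4 divides the order of $b$, let $P$ be the Sylow 2-subgroup of $\langle b\rangle$ and $A$ its subgroup of order 2. This is type I. Otherwise let $c$ be the involution in $\langle b\rangle$, and let $A\subset\langle b\rangle$ have odd prime order. This is type II, with $\rho=1$ and $\epsilon(c)=-1$. In both cases $P$ is cyclic with an antiunitary generator. That generator acts on the circle by a reflection, and its square generates a group containing $A$. ∎

Assume for a contradiction that condition 2 fails, and fix $P$, $A$ and $q$ as in the lemma. From now on the coefficients are $\mathbb F_q$, unless stated otherwise. Put $V'=V^A$ and $n'=\dim_{\mathbb C}V'<n$.

We have $n'\ge1$. Indeed, for $\ell\ge6C$, Proposition 4.3(a) and Lemma 6.1 produce a visible circle at a level in $(0,2)$. It is the only one at its level, so its characteristic is $P$-invariant. By Lemma 6.3, that characteristic lies in $V'$.

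Let $D(t)$ and $D'(t)$ be the dimensions of the homology spheres $Y_t$ and $Y_t^A$. Let $d(t)$ and $d'(t)$ be their normalized degrees, in the models of $V$ and $V'$ respectively.

**Proposition 6.4.** *For every $\ell$ and every regular $t\in(0,2)$, we have $d(t)-d'(t)=n-n'$.*

*Proof.* We show that the residue of $(D-D')/2$ modulo some integer $o\ge2$ is independent of $t$. By Corollary 6.2, $(D-D')/2$ changes by at most 1 at a critical value. It is then constant, and Lemma 3.4 gives its value.

**Type I.** After approximating $\varphi_t$ by a smooth invariant function, $Y$ is a finite $\mathbb T\rtimes P$-complex. So $\chi(Y/\mathbb T)$ is congruent modulo $q$ to the Euler characteristic of the $P$-fixed set of $Y/\mathbb T$, and the same holds for $Y^A$.

A $P$-invariant $\mathbb T$-orbit is a point or a circle, and $A$ fixes it pointwise by Lemma 6.3. The two $P$-fixed sets therefore coincide.

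Both $Y$ and $Y^A$ are rational homology spheres, with $\mathbb T$-fixed sets $S(V)$ and $S(V')$. By (S3),
$$\frac{D+1}2-n\equiv\frac{D'+1}2-n'\pmod q.$$
Take $o=q$.

**Type II.** The element $c$ multiplies the generator of $H^2(B\mathbb T)$ by $\epsilon=\epsilon(c)$. It has degree $\epsilon^n$ on $S(V)$ and $\epsilon^{n'}$ on $S(V')$. Applying (S3) to $\mathbb T$ gives
$$\deg(c|Y)=\epsilon^{(D+1)/2},\qquad\deg(c|Y^A)=\epsilon^{(D'+1)/2}.$$
These signs are also the degrees modulo $q$, since both spaces are homology spheres over $\mathbb Z_{(q)}$.

On $H^2(BA)$, the element $c$ acts by $\rho^{\pm1}$. Applying (S3) to $A$ now gives
$$(\epsilon\rho)^{(D-D')/2}=1\quad\text{in }\mathbb F_q.$$
Take for $o$ the multiplicative order of $\epsilon\rho$.

**Type III.** By (S2), $D-D'=\sum_B(D^B-D')$, where $B$ runs over the subgroups of index $q$ in $A$. Each term is even by Corollary 6.2.

The group $\langle c\rangle$ permutes these subgroups and preserves $D^B$. It fixes none of them, because $A$ is irreducible of rank at least 2. All orbits thus have size divisible by $p$. Take $o=p$. ∎

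### 6.3 Proof of Theorem 1.1

Fix $\ell\ge6C$, and consider the model of $V'$. By Lemma 3.4, its sublevel sets begin as spheres of normalized degree $n'$. By Proposition 4.3(a), there is a first critical value $t_1<2$ with a visible circle. Let $\gamma$ be the corresponding closed orbit in $V'$.

By Corollary 6.2, its local homology is nonzero in normalized degree $n'+1$. Lemma 3.5(3) then gives $\mu'_-(\gamma)\le n'+1$, where primes denote indices computed in $V'$.

The linearized flow along $\gamma$ commutes with $A$, so it splits as $\Psi'\oplus\Psi''$ on $V'\oplus V'^\perp$. By dynamical convexity,
$$\mu_-(\Psi'')=\mu_-(\gamma)-\mu'_-(\gamma)\ge n-n'.$$
The path $\Psi''$ lies in $Sp(2(n-n'))$. The strict inequality in (2.1) therefore gives
$$\Delta(\gamma)-\Delta'(\gamma)=\Delta(\Psi'')>0.\tag{6.1}$$

Now let $k=q^j$, and pass to the models of length $k\ell$. The iterate $\gamma^k$ gives a critical circle at the level $t_1$. It is fixed pointwise by the $q$-group $A\times\mathbb Z/k$, where $\mathbb Z/k$ acts by translations through multiples of $\ell$. The fixed subspace is the model of $V'$ with length $\ell$, and there the circle is visible.

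By Lemma 3.5(4), the circle of $\gamma^k$ is visible in the models of both $V'$ and $V$. By Corollary 6.2 and Lemma 3.5(3), for $t$ just above $t_1$,
$$|d(t)-k\Delta(\gamma)|\le n,\qquad|d'(t)-k\Delta'(\gamma)|\le n'.$$
Proposition 6.4 now gives $k\,\Delta(\Psi'')\le2n$ for every power $k$ of $q$. This contradicts (6.1). ∎

*Proof of Corollary 1.2.* Each energy level above the minimum is compact, encloses the origin and has positive definite second fundamental form. It is therefore dynamically convex. If $b$ is the given orthogonal map, then $(q,p)\mapsto(bq,-bp)$ is an antiunitary symmetry of finite order whose square is not the identity. Theorem 1.1 applies.

For the chain, $W$ has positive definite Hessian on $\{\sum q_j=0\}$ and a critical point at $0$. The cyclic shift of the particles has order $N$. ∎

## A Appendix

### A.1 Smoothness near critical points

**Lemma A.1.** *The function $\varphi_t(v)$ is smooth in $(t,v)$ near each nonzero critical point. Hence so is $\vartheta$.*

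*Proof.* The minimizer $u=v+w$ is the unique solution of
$$\pi^\perp\big(\nabla F_t^*(u)-Ru\big)=0,$$
where $\pi^\perp$ is the projection to $E^\perp$. At a nonzero critical point, $u$ is smooth and nowhere zero. Near such a function, the left side is a smooth map of continuous functions satisfying the boundary condition.

Its linearization in $w$ is the compression to $E^\perp$ of an invertible multiplication operator plus a compact operator. It is therefore Fredholm of index zero, and it is injective by strong convexity. The implicit function theorem applies. ∎

### A.2 Local homology of iterates

The following is the Gromoll–Meyer bound [GM] in our model.

**Lemma A.2.** *Let $x$ be a simple closed orbit of period $a$, and let $h=1$. The dimension of the local homology of $x^k$, in $S(E)$ or in $S(E)/\Gamma$, is bounded independently of $k$ and $\ell$, provided that $t=ka/\ell\in[\frac12,2]$.*

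*Proof.* By the Wang sequence, it suffices to bound the critical groups of $\vartheta$ on a normal slice. Let $k_x$ be a common multiple of the orders of those Floquet multipliers of $x$ that are roots of unity. Put $k_0=\gcd(k,k_x)$, so that $\nu(x^k)=\nu(x^{k_0})$.

Translation by $\ell_0=\ell k_0/k$ then acts trivially on the kernel of the Hessian. By the equivariant splitting lemma and the shifting theorem, the critical groups agree up to a shift with those in the fixed subspace. That subspace is the model of length $\ell_0=k_0a/t$, and the critical circle there is that of $x^{k_0}$.

There are finitely many values of $k_0$, and $\ell_0$ lies in a compact interval of positive numbers. Remove from this interval the finitely many lengths at which an eigenvalue of $L$ equals $-K$ or $\pm5K$. None of them occurs, because $\ell_0$ is rational and $K/\pi$ is not.

On each remaining interval, after rescaling time, the functions $\vartheta$ and the isolated critical circle vary continuously with $\ell_0$. The critical groups are then constant [Ch, Ch. I]. So only finitely many critical groups occur up to shift, and each is finite dimensional. ∎

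## References

[ALM] M. Abreu, H. Liu, L. Macarini, *Symmetric periodic Reeb orbits on the sphere*, arXiv:2211.16470.

[Al] S. Allais, *On the Hofer–Zehnder conjecture on $\mathbb CP^d$ via generating functions*, arXiv:2010.14172.

[Bo] A. Borel, *Seminar on Transformation Groups*, Princeton, 1960.

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Ch] K.-C. Chang, *Infinite Dimensional Morse Theory and Multiple Solution Problems*, Birkhäuser, 1993.

[CDZ] Z. Chen, S. Deng, H. Zhang, *Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces*, arXiv:2610.21054; *Infinitely many closed geodesics on manifolds with finite fundamental group*, arXiv:2612.19995.

[CGG1] E. Çineli, V. Ginzburg, B. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, arXiv:2410.13093.

[CGG2] E. Çineli, V. Ginzburg, B. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.

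[CHHL1] D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu, *Contact three-manifolds with exactly two simple Reeb orbits*, Geom. Topol. 27 (2023).

[CHHL2] D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu, *Proof of Hofer–Wysocki–Zehnder's two or infinity conjecture*, arXiv:2310.07636.

[D] L. Digiosia, *Cylindrical contact homology of links of simple singularities*, arXiv:2211.14690.

[DN] L. Digiosia, J. Nelson, *A contact McKay correspondence for links of simple singularities*, arXiv:2107.07102.

[Ek] I. Ekeland, *Convexity Methods in Hamiltonian Mechanics*, Springer, 1990.

[Gi] A. Givental, *Nonlinear generalization of the Maslov index*, Adv. Soviet Math. 1 (1990).

[GKPS] G. Granja, Y. Karshon, M. Pabiniak, S. Sandon, *Givental's non-linear Maslov index on lens spaces*, arXiv:1704.05827.

[GM] D. Gromoll, W. Meyer, *On differentiable functions with isolated critical points*, Topology 8 (1969); *Periodic geodesics on compact Riemannian manifolds*, J. Differential Geom. 3 (1969).

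[HWZ] H. Hofer, K. Wysocki, E. Zehnder, *The dynamics on three-dimensional strictly convex energy surfaces*, Ann. of Math. 148 (1998).

[Hu] B. Huppert, *Endliche Gruppen I*, Springer, 1967.

[KS] A. Kislev, E. Shelukhin, *Bounds on spectral norms and barcodes*, Geom. Topol. 25 (2021).

[Li] H. Liu, *Multiplicity and stability of closed characteristics on compact convex P-cyclic symmetric hypersurfaces in $\mathbb R^{2n}$*, arXiv:2102.06832.

[LLZ] C. Liu, Y. Long, C. Zhu, *Multiplicity of closed characteristics on symmetric convex hypersurfaces in $\mathbb R^{2n}$*, Math. Ann. 323 (2002).

[Lo] Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.

[MR] M. McLean, A. Ritter, *The McKay correspondence for isolated singularities via Floer theory*, J. Differential Geom. 124 (2023).

[MM] G. Miller, H. Moreno, *Non-abelian groups in which every subgroup is abelian*, Trans. Amer. Math. Soc. 4 (1903).

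[OA] OpenAI, *Infinitely many closed geodesic images on every Riemannian sphere*, preprint, September 2026.

[SZ] D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).

[Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

[Vi] C. Viterbo, *Equivariant Morse theory for starshaped Hamiltonian systems*, Trans. Amer. Math. Soc. 311 (1989).
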